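\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HBM}{H^{BM}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

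\begin{document}

\title{Invertible correspondences between $K$-equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}

Two birational smooth varieties $X$ and $Y$ are $K$-equivalent if their canonical divisors agree on a common resolution. Birational Calabi--Yau manifolds are examples, and so are any two crepant resolutions of a singular variety. In the projective case $X$ and $Y$ have the same Betti and Hodge numbers, by theorems of Batyrev and Kontsevich. The proofs compare integrals and do not produce a map. Wang has conjectured that the equalities come from an algebraic correspondence, namely the graph of the birational map, possibly corrected by degenerate terms, and that this correspondence is an isomorphism of Chow motives (see \cite[\S\S3--4]{W2}, \cite{LLW,FW}).

We prove the existence of such a correspondence modulo homological equivalence, in all dimensions and without assuming any standard conjecture. The result is relative, and holds at every prime. Suppose that $f:X\to S$ and $g:Y\to S$ are proper and $K$-equivalent over $S$, and let $\ell$ be a prime. Then one can add to the graph an effective cycle, supported on the product of the exceptional loci, so that the sum is invertible with $\ZZ_{(\ell)}$-coefficients and has an algebraic inverse. It follows that $K$-equivalent projective varieties have isomorphic Grothendieck motives. It also follows that the derived direct images $f_*k$ and $g_*k$ are isomorphic for every field or local ring $k$, and that $X$ and $Y$ have isomorphic topological $K$-groups and complex cobordism groups.

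We show that the same cycle is an isomorphism of rational Chow motives if $\dim X\le 5$, and in any dimension if the fibres of $f$ and $g$ have dimension at most $3$. For Chow motives in general we fall short of Wang's conjecture. Our correspondence also depends on choices, whereas the conjecture asks for a canonical one.

\subsection{Outline}

In Section~\ref{sec-def} we define a category of correspondences whose supports are constrained both by $S$ and by the open set on which $X$ and $Y$ agree (Definition~\ref{def-corr}). The blow-up formula holds in it (Proposition~\ref{prop-blowup}). After passing to homology classes and reducing modulo an integer, the category becomes Krull--Remak--Schmidt. Its Grothendieck group is then a free module over $\ZZ[L^{\pm1}]$, where $L$ is the Tate twist (Lemma~\ref{lem-free}). This is the point of the construction: an identity between classes, even one with denominators, gives an actual isomorphism.

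Section~\ref{sec-main} contains the main result, Theorem~\ref{thm-main}. The required identity is the change of variables formula, which we prove in the form we need in Section~\ref{subsec-change}. Section~\ref{subsec-non} shows that the correction term cannot be omitted, and that the theorem has no analogue in characteristic $2$ for an inequality of canonical divisors.

Section~\ref{sec-app} treats four applications: direct images (\ref{subsec-sheaves}), homological motives (\ref{subsec-hom}), complex oriented cohomology (\ref{subsec-MU}) and Chow motives (\ref{subsec-chow}).

\subsection{Related work}

\subsubsection{Integration}
Equality of Betti numbers was proved by $p$-adic integration \cite{Ba,W1}. The same method compares $\ell$-adic Galois representations up to semisimplification \cite{It}. Kontsevich's motivic integration \cite{DL} gives $[X]=[Y]$ in a completed Grothendieck ring; for a recent categorical refinement see \cite{Zh}. From this equality one deduces that $X$ and $Y$ have isomorphic integral cohomology groups (see \cite{SS}, and \cite{GS} for an earlier source), and that the generalised Hodge conjecture holds for both or for neither \cite{AK}.

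Split Grothendieck groups have been used to extract integral information from classes of varieties by Gillet--Soul\'e \cite{GS}, Ekedahl \cite{Ek} and Efimov \cite{Ef}. We use the same device, together with Bittner's presentation \cite{Bi}, for a category in which every morphism is an algebraic cycle with controlled support.

\subsubsection{Motives of flops}
Isomorphisms of Chow motives are known for particular geometries, including ordinary and Mukai flops \cite{LLW}, certain stratified Mukai flops \cite{FW} and birational hyperk\"ahler varieties \cite{Ri}. Relative motives and cancellation of Tate twists are applied to simple $K$-equivalences in \cite{Roof}.

The closest general result is due to Zargar \cite{Za}, who deduces the isomorphism of Chow motives from conjectural properties of the category of motives, such as the existence of a motivic $t$-structure. Modulo numerical equivalence one can cancel summands by semisimplicity, but lifting such an isomorphism to cohomology is not known to be possible without conjectures. For Calabi--Yau manifolds, McLean \cite{McL} compares quantum cohomology rings by Floer theory; his maps are not constructed from algebraic cycles. As far as we know, even the existence of a correspondence inducing an isomorphism on rational cohomology was open.

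\subsubsection{Modular direct images}
The use of the Krull--Remak--Schmidt theorem as a substitute for the Decomposition Theorem is due to Soergel \cite{So} and to Juteau, Mautner and Williamson \cite{JMW}. We also need the formula of \cite{JMW} for multiplicities in terms of intersection forms. McNamara \cite{McN} and Hone--Williamson \cite{HW} proved that the direct images of the constant sheaf under all resolutions of a variety share one summand with dense support. Theorem~\ref{thm-sheaves} shows that for crepant resolutions all the other summands agree as well.

\section{Definitions and first properties}\label{sec-def}

\subsection{Notation and assumptions}

We fix a subfield $F\subset\CC$. A variety is a reduced separated scheme of finite type over $F$. Homology groups and sheaves refer to complex points with the classical topology, and direct images of sheaves are derived. We write $\CH_d$ for Chow groups and $\HBM_d$ for Borel--Moore homology, both with integral coefficients unless we say otherwise. For intersection theory we follow \cite{Ful}.

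Let $K_0(\Var/T)$ be the Grothendieck group of varieties over $T$. It is a $\ZZ[L]$-module, with $L$ acting as the product with the affine line. For $m\ge1$ we put
\[
P_m=1+L+\dots+L^{m-1}.
\]

An idempotent complete additive category with finite $\Hom$ groups is Krull--Remak--Schmidt: each object is a finite sum of indecomposable objects, uniquely up to isomorphism and order \cite[\S4]{Kr}. Its split Grothendieck group is therefore free on the classes of indecomposable objects, and objects with the same class are isomorphic.

\subsection{Correspondences over a base}

\begin{defi}
A \textbf{base} $\bS=(S,U)$ is a morphism of varieties $U\to S$, where $U$ may be empty. A \textbf{model} over $\bS$ is a smooth variety $T$ with a proper morphism $T\to S$, an open subset $T^\circ\subset T$ and a proper $S$-morphism $T^\circ\to U$. We write $\partial T=T\setminus T^\circ$. For two models we set
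\[
T\times_\bS T'=(T^\circ\times_UT'^\circ)\ \cup\ (\partial T\times_S\partial T')\ \subset\ T\times_ST'.
\]
\end{defi}

A smooth variety $W$ which is proper over a model $T$ is again a model, with $W^\circ$ the inverse image of $T^\circ$.

\begin{lem}\label{lem-closed}
The subset $T\times_\bS T'$ is closed in $T\times_ST'$. If $(x,y)\in T\times_\bS T'$ and $(y,z)\in T'\times_\bS T''$, then $(x,z)\in T\times_\bS T''$.
\end{lem}

\begin{proof}
The variety $T^\circ\times_UT'^\circ$ is proper over $T^\circ$, hence closed in $T^\circ\times T'$. Likewise it is closed in $T\times T'^\circ$. The remaining points of its closure therefore lie in $\partial T\times_S\partial T'$. The second assertion follows by separating the cases $y\in T'^\circ$ and $y\in\partial T'$.
\end{proof}

\begin{defi}\label{def-corr}
The objects of the additive category $\cC(\bS)$ are finite formal sums of symbols $h(T)\tw i$, where $T$ is a connected model and $i\in\ZZ$. The morphisms are
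\[
\Hom(h(T)\tw i,h(T')\tw j)=\CH_{\dim T+i-j}(T\times_\bS T').
\]
Composition is $\beta\circ\alpha=p_{13*}\Delta_{T'}^!(\alpha\times\beta)$, where $\Delta_{T'}^!$ is the refined Gysin map of the diagonal of $T'$. For an arbitrary model, $h(T)$ denotes the sum over its components.
\end{defi}

By Lemma~\ref{lem-closed} the push-forward $p_{13*}$ is proper and has the right target. The proof of associativity is the usual one \cite[\S16.1]{Ful}. For $U=\emptyset$ we recover the relative correspondences of Corti and Hanamura \cite{CH}.

\begin{remark}\label{rem-basic}~
\begin{enumerate}
\item For a model $T$, put $A_T(W)=\CH_*(T\times_\bS W)=\bigoplus_i\Hom(h(T)\tw i,h(W))$. Let $u:W\to W'$ be proper, with $W^\circ=u^{-1}(W'^\circ)$. Then $T\times_\bS W$ is the inverse image of $T\times_\bS W'$. The graph of $u$ acts on $A_T$ as $u_*$, and its transpose acts as $u^!$. The first Chern class of a line bundle on $W$, placed on the diagonal, acts by cap product.
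\item Restriction to the open sets $T^\circ$ is a functor $\cC(\bS)\to\cC(U,\emptyset)$.
\item If $S$ is complete, forgetting supports is a functor to the category of Chow motives over $F$.
\end{enumerate}
\end{remark}

\subsection{Blow-ups}

\begin{prop}\label{prop-blowup}
Let $C$ and $W$ be connected models.
\begin{enumerate}
\item If $\pi:E\to C$ is the projectivisation of a vector bundle of rank $c$, then $h(E)\cong\bigoplus_{i=0}^{c-1}h(C)\tw i$.
\item If $C\subset W$ is closed of codimension $c\ge1$, with the induced structure of a model, and $b:\widetilde W\to W$ is the blow-up of $C$, then
\[
h(\widetilde W)\cong h(W)\oplus\bigoplus_{i=1}^{c-1}h(C)\tw i.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By the Yoneda lemma it is enough to give correspondences which induce isomorphisms on $A=A_T$ for every $T$. Let $\xi=c_1(\cO_E(1))$. The projective bundle theorem \cite[Theorem 3.3]{Ful} gives
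\[
A(E)=\bigoplus_{i=0}^{c-1}\xi^i\pi^*A(C),
\]
which proves (1). The kernel of $\pi_*$ is the sum of the terms with $i\le c-2$.

For (2), let $j:E\to\widetilde W$ be the exceptional divisor. The graph of $b$ composed with its transpose is $(b,b)_*[\widetilde W]=\Delta_W$. Hence $b_*b^!=1$ and $A(\widetilde W)=b^!A(W)\oplus\ker b_*$. By \cite[Example 1.8.1]{Ful} the sequence
\[
A(E)\xrightarrow{(\pi_*,-j_*)}A(C)\oplus A(\widetilde W)\longrightarrow A(W)\longrightarrow0
\]
is exact, so $\ker b_*=j_*(\ker\pi_*)$. Finally $j^!j_*=-\xi$ is injective on $\ker\pi_*$. Thus $b^!$ and the maps $j_*\xi^i\pi^*$ for $0\le i\le c-2$ give the isomorphism.
\end{proof}

\subsection{Homological correspondences and reduction modulo $N$}

\begin{defi}
The category $\cH(\bS)$ has the same objects as $\cC(\bS)$. Its morphism groups are the images of the cycle class maps
\[
\CH_d(T\times_\bS T')\longrightarrow\HBM_{2d}(T\times_\bS T').
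\]
For a subring $\Lambda\subset\QQ$, we obtain $\cH(\bS)_\Lambda$ and $\cC(\bS)_\Lambda$ by tensoring morphism groups with $\Lambda$.
\end{defi}

Cycle classes commute with products, refined Gysin maps and proper push-forward \cite[Chapter 19]{Ful}. So composition is well defined in $\cH(\bS)$, and it is convolution in Borel--Moore homology \cite[\S2.7]{CG}. The morphism groups of $\cH(\bS)$ are finitely generated.

Fix $N\ge2$. Reduce all morphism groups of $\cH(\bS)$ modulo $N$, and let $\cK_N$ be the idempotent completion of the resulting category. Let $G_N$ be the split Grothendieck group of $\cK_N$. It is a $\ZZ[L^{\pm1}]$-module, with $L$ acting by $\tw1$.

\begin{lem}\label{lem-free}
The $\ZZ[L^{\pm1}]$-module $G_N$ is free. Two objects of $\cK_N$ with the same class in $G_N\otimes_{\ZZ[L]}\QQ(L)$ are isomorphic.
\end{lem}

\begin{proof}
The category $\cK_N$ has finite $\Hom$ groups, so it is Krull--Remak--Schmidt. There are no cycles of negative dimension, so every object $B$ satisfies $\Hom(B,B\tw m)=0$ for $m\gg0$. If $B\cong B\tw m$ with $m>0$, then $B\cong B\tw{rm}$ for all $r$, and hence $B=0$. Thus the twists permute the indecomposable classes freely, and $G_N$ is free. In particular it embeds in $G_N\otimes\QQ(L)$, which gives the second assertion.
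\end{proof}

\begin{lem}\label{lem-measure}
For each model $T$ there is a $\ZZ[L]$-linear map
\[
\mu_T:K_0(\Var/T)\to G_N
\]
with $\mu_T[W]=[h(W)]$ for every smooth variety $W$ which is proper over $T$.
\end{lem}

\begin{proof}
By \cite[Theorem 5.1]{Bi}, the group $K_0(\Var/T)$ is generated by the classes of such $W$, subject only to $[\emptyset]=0$ and to the relations $[\widetilde W]-[E]=[W]-[C]$ for blow-ups along smooth centres. These relations hold in $G_N$ by Proposition~\ref{prop-blowup}. Linearity follows from $L[W]=[W\times\PP^1]-[W]$ and $h(W\times\PP^1)\cong h(W)\oplus h(W)\tw1$.
\end{proof}

\section{$K$-equivalence and invertible correspondences}\label{sec-main}

\subsection{$K$-equivalence}\label{subsec-K}

For a proper birational morphism $Z\to X$ of smooth varieties, $K_{Z/X}$ denotes the divisor of its Jacobian determinant.

\begin{defi}
Let $f:X\to S$ and $g:Y\to S$ be proper morphisms from connected smooth varieties of dimension $n$. A birational map $\phi:X\dashrightarrow Y$ over $S$ is a \textbf{$K$-equivalence} if there are a smooth variety $Z$ and proper birational morphisms $p:Z\to X$ and $q:Z\to Y$ with $q=\phi\circ p$ and $K_{Z/X}=K_{Z/Y}$.
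\end{defi}

Two crepant resolutions of $S$ are $K$-equivalent over $S$. A birational map between smooth projective varieties with nef canonical divisors is a $K$-equivalence over a point \cite{W1}.

For the rest of the paper we fix such a $\phi$. Let $D$ be the support of $K_{Z/X}$. After blowing up inside $D$ we may assume that it is a simple normal crossings divisor. Let $U\subset X$ be the largest open set on which $\phi$ is an open immersion, and put $\bS=(S,U)$. Then $X$ and $Y$ are models over $\bS$, with $X^\circ=U$ and $Y^\circ=\phi(U)$.

\begin{lem}\label{lem-codim}
The maps $p$ and $q$ define the same structure of a model on $Z$. Both $\partial X$ and $\partial Y$ have dimension at most $n-2$.
\end{lem}

\begin{proof}
We have $q=\phi p$ on $p^{-1}(U)$ and $p=\phi^{-1}q$ on $q^{-1}(\phi(U))$. So these open sets coincide, which is the first assertion.

On $Z\setminus D$ the maps $p$ and $q$ are \'etale and birational, hence open immersions. Therefore $p(Z\setminus D)\subset U$. Now $p$ is an isomorphism over the complement of a set of codimension at least $2$ in $X$, and this complement lies in $p(Z\setminus D)$. The same argument applies to $q$.
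\end{proof}

Let $\Gamma_\phi$ be the closure of the graph of $\phi|_U$. Every $n$-cycle on $X\times_\bS Y$ has the form $\lambda\Gamma_\phi+\delta$, with $\lambda\in\ZZ$ and $\delta$ supported on $\partial X\times_S\partial Y$. We call $\lambda$ its \textbf{degree}, and use the same term for morphisms $h(Y)\to h(X)$ and $h(X)\to h(X)$. The degree can be read off after restriction to $U$. It therefore depends only on the morphism in $\cH(\bS)$, and it is multiplicative under composition.

\subsection{Change of variables}\label{subsec-change}

The formula in this section is Kontsevich's, in a form which needs no completion. The proof by weak factorisation is known (compare \cite{Ve,Al}). We include it because we need the identity relative to $X$.

Let $W\to T$ be a proper birational morphism of connected smooth varieties. Let $B=\bigcup B_i$ be a simple normal crossings divisor on $W$ containing the support of $K_{W/T}$, and write $K_{W/T}=\sum(m_i-1)B_i$. For a set of indices $I$, put $B_I=\bigcap_{i\in I}B_i$ and $B_I^\circ=B_I\setminus\bigcup_{i\notin I}B_i$, where $B_\emptyset=W$. Define
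\begin{equation}\label{eq-Phi}
\Phi(W,B)=\sum_I[B_I^\circ]\prod_{i\in I}P_{m_i}^{-1}=\sum_J[B_J]\prod_{j\in J}(P_{m_j}^{-1}-1)
\end{equation}
in $K_0(\Var/T)\otimes_{\ZZ[L]}\QQ(L)$. The two sums agree because $[B_J]=\sum_{I\supset J}[B_I^\circ]$.

\begin{lem}\label{lem-Phi}
Let $\widetilde W\to W$ be the blow-up of a connected smooth centre $C\ne W$ having simple normal crossings with $B$. Let $\widetilde B$ be the inverse image of $B\cup C$. Then $\Phi(\widetilde W,\widetilde B)=\Phi(W,B)$.
\end{lem}

\begin{proof}
Let $c$ be the codimension of $C$, and let $J$ be the set of $j$ with $C\subset B_j$. Zariski locally, $C$ is cut out by coordinates $x_1,\dots,x_c$ which include equations of the $B_j$ for $j\in J$. Put $n_a=m_j$ if $x_a$ defines $B_j$, and $n_a=1$ for the other $a$. The number attached to the exceptional divisor is $m=n_1+\dots+n_c$.

Nothing changes away from $C$. Over $C\cap B_I^\circ$ the exceptional divisor is locally a product with $\PP^{c-1}$. The strict transforms of the $B_j$ with $j\in J$ meet this $\PP^{c-1}$ in coordinate hyperplanes, and those of the $B_i$ with $i\in I\setminus J$ contain it. Decompose $\PP^{c-1}$ into torus orbits. Since $L-1+P_r^{-1}=L^rP_r^{-1}$, we have
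\[
\sum_{A\subsetneq\{1,\dots,c\}}(L-1)^{c-1-|A|}\prod_{a\in A}P_{n_a}^{-1}
=\frac{L^m-1}{L-1}\prod_{a=1}^cP_{n_a}^{-1}=P_m\prod_{j\in J}P_{m_j}^{-1}.
\]
The factor $P_m$ cancels the weight of the exceptional divisor. Hence the points over $C\cap B_I^\circ$ contribute $[C\cap B_I^\circ]\prod_{i\in I}P_{m_i}^{-1}$ to both sides.
\end{proof}

\begin{prop}\label{prop-change}
We have $\Phi(Z,D)=[X]$ in $K_0(\Var/X)\otimes\QQ(L)$, and $\Phi(Z,D)=[Y]$ in $K_0(\Var/Y)\otimes\QQ(L)$.
\end{prop}

\begin{proof}
By symmetry we need only treat $X$. Put $V=Z\setminus D$, which is also an open subset of $X$. Choose smooth completions $\overline X$ and $\overline Z$ such that $p$ extends to $\overline Z\to\overline X$ and $\overline Z\setminus V$ is a simple normal crossings divisor. The inverse image of $X$ is $Z$, as $p$ is proper. It suffices to prove $\Phi(\overline Z,\overline Z\setminus V)=[\overline X]$ over $\overline X$ and then restrict to $X$.

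Principalise the ideal of $\overline X\setminus V$ by blow-ups as in Lemma~\ref{lem-Phi}, starting from the empty divisor and allowing centres of codimension one \cite[Chapter 3]{Ko}. This gives $Z'\to\overline X$ such that $Z'\setminus V$ is a simple normal crossings divisor and
\[
\Phi(Z',Z'\setminus V)=\Phi(\overline X,\emptyset)=[\overline X].
\]

We now apply weak factorisation (\cite[Theorem 0.3.1]{AKMW}, \cite[Theorem 2.1]{Bi}). It joins $\overline Z$ to $Z'$ by a chain of complete smooth varieties $W_i\supset V$ with the following properties. Each $W_i$ maps to $\overline Z$ or to $Z'$. Each $W_i\setminus V$ is a simple normal crossings divisor. Consecutive terms differ by the blow-up of a smooth centre which lies in this divisor and has simple normal crossings with it. In particular every $W_i$ maps to $\overline X$, and Lemma~\ref{lem-Phi} shows that $\Phi(W_i,W_i\setminus V)$ is independent of $i$.
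\end{proof}

\subsection{Existence of an invertible correspondence}

\begin{thm}\label{thm-main}
Let $\phi:X\dashrightarrow Y$ be a $K$-equivalence over $S$, and let $N\ge2$. There are an effective $n$-cycle $\delta$ on $\partial X\times_S\partial Y$ and an integer $M\ge1$ prime to $N$ such that
\[
\Gamma=\Gamma_\phi+\delta:h(X)\to h(Y)
\]
is an isomorphism in $\cH(\bS)_{\ZZ[1/M]}$.
\end{thm}

\begin{proof}
Apply $\mu_X$ and $\mu_Y$ to the two identities of Proposition~\ref{prop-change}, using the second sum in \eqref{eq-Phi}. The integers $m_j$ are the same in both cases, because $K_{Z/X}=K_{Z/Y}$. The smooth varieties $D_J$ are the same models in both cases, by Lemma~\ref{lem-codim}. Therefore
\[
[h(X)]=\sum_J[h(D_J)]\prod_{j\in J}(P_{m_j}^{-1}-1)=[h(Y)]\qquad\text{in }G_N\otimes\QQ(L).
\]
By Lemma~\ref{lem-free}, $h(X)$ and $h(Y)$ are isomorphic in $\cK_N$. In other words, there are $n$-cycles $\Gamma$ on $X\times_\bS Y$ and $\Gamma'$ on $Y\times_\bS X$ which satisfy, in $\cH(\bS)$,
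\begin{equation}\label{eq-modN}
\Gamma'\Gamma\in1+N\End(h(X)),\qquad\Gamma\Gamma'\in1+N\End(h(Y)).
\end{equation}

Their degrees $\lambda$ and $\lambda'$ satisfy $\lambda\lambda'\equiv1\pmod N$. We may replace $\Gamma$ by $\lambda'\Gamma$ and $\Gamma'$ by $\lambda\Gamma'$, and then change any coefficient of $\Gamma$ by a multiple of $N$, without affecting \eqref{eq-modN}. So we can assume that $\Gamma=\Gamma_\phi+\delta$ with $\delta$ effective.

Write $u=\Gamma'\Gamma=1+Nv$. The ring $\End(h(X))$ is a finitely generated abelian group, so $v$ satisfies an equation $v^r+a_1v^{r-1}+\dots+a_r=0$ with $a_i\in\ZZ$. Multiplying by $N^r$ gives
\[
(u-1)^r+Na_1(u-1)^{r-1}+\dots+N^ra_r=0.
\]
As a polynomial in $u$, the left side has constant term congruent to $(-1)^r$ modulo $N$. Hence $u$ becomes invertible once we invert an integer prime to $N$. The same is true of $\Gamma\Gamma'$. After inverting the product of these two integers, $\Gamma$ has a left and a right inverse.
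\end{proof}

\begin{remark}\label{rem-W}
Since $\Gamma$ is effective, it is the push-forward of $[W]$ under a proper morphism $(a,b):W\to X\times_SY$, where $W$ is smooth of pure dimension $n$. Indeed, take a disjoint union of resolutions of the components of $\Gamma$, repeated according to their multiplicities.
\end{remark}

\subsection{Non-examples}\label{subsec-non}

In this section $F=\CC$. The first example shows that $\delta$ cannot always be taken to be zero.

\begin{ex}
Let $r\ge2$ and let $\phi$ be the Mukai flop from $X=T^*\PP^r$ to $Y=T^*\check\PP^r$, over their common affinisation $S$. Then $\Gamma_\phi$ is the blow-up of either zero section, and its exceptional divisor is the incidence variety of points and hyperplanes. On a fibre $H\subset\PP^r$ of the projection to $\check\PP^r$, the excess normal bundle for $p$ is $\Omega_H$. Hence $\Gamma_\phi$ sends $[\PP^r]$ to $(-1)^{r-1}r[\check\PP^r]$.

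These two classes generate the groups of morphisms from $h(\{0\})\tw r$ to $h(X)$ and $h(Y)$, where $0\in S$ is the vertex. So $\Gamma_\phi$ is not invertible over $\ZZ[1/M]$ unless $r$ is.
\end{ex}

If one has only an inequality $p^*K_X\le q^*K_Y$, one might expect $f_*k$ to be a direct summand of $g_*k$. To test this we use \cite[Proposition 3.2]{JMW}: for a field $k$, the multiplicity of the skyscraper sheaf $k_s[m]$ as a summand of $f_*k[n]$ is the rank of the intersection form
\begin{equation}\label{eq-form}
H_{n+m}(f^{-1}(s);k)\times H_{n-m}(f^{-1}(s);k)\to k.
\end{equation}

\begin{ex}
Let $S$ be the fourfold of $2\times3$ matrices of rank at most one. It has two standard resolutions $X$ and $T$, with fibres $\PP^2$ and $\PP^1$ over $0$. They are the total spaces of $\cO(-1)^{\oplus2}$ and $\cO(-1)^{\oplus3}$. The matrices whose last column is zero and whose remaining block is symmetric define a smooth surface $C\subset T$. It is the total space of $\cO_{\PP^1}(-2)$. Let $Y$ be the blow-up of $T$ along $C$.

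On a common resolution, $K_Y-K_T$ is the divisor defined by the ideal of $C$, and $K_X-K_T$ is the divisor defined by the ideal of $\PP^1$. Since $\PP^1\subset C$, we have $K_X\le K_Y$.

The fibre $\PP^2\subset X$ has self-intersection $c_2(\cO(-1)^{\oplus2})=1$. The fibre of $Y$ over $0$ is the ruled surface over $\PP^1\subset C$ in the exceptional divisor. Its self-intersection is $-(\PP^1\cdot\PP^1)_C=2$. Hence, if $k$ has characteristic $2$, the sheaf $k_0$ is a summand of $f_*k[4]$ but not of $g_*k[4]$. So $f_*k$ is not a summand of $g_*k$.
\end{ex}

\section{Applications}\label{sec-app}

Throughout this section $N$, $M$ and $\Gamma$ are as in Theorem~\ref{thm-main}, and $W$, $a$ and $b$ are as in Remark~\ref{rem-W}. For an open set $V\subset S(\CC)$, a subscript $V$ denotes its inverse image.

\subsection{Direct images}\label{subsec-sheaves}

Let $k$ be a commutative ring. The maps $a$ and $b$ are proper maps between oriented manifolds of the same dimension. Pull-back along $a$ and the trace along $b$ therefore define a morphism of complexes on $S$,
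\begin{equation}\label{eq-sheafmap}
f_*k\longrightarrow(fa)_*k=(gb)_*k\longrightarrow g_*k.
\end{equation}

\begin{thm}\label{thm-sheaves}
If $M$ is invertible in $k$, then \eqref{eq-sheafmap} is an isomorphism. In particular, $f_*k\cong g_*k$ whenever $k$ is a field or a local ring.
\end{thm}

\begin{proof}
It suffices to check that \eqref{eq-sheafmap} is an isomorphism on hypercohomology over every open set $V$. There it is the map
\[
b_*a^*:H^\bullet(X_V;k)\to H^\bullet(Y_V;k).
\]
Under Poincar\'e duality, this is convolution with the class of $\Gamma$ on Borel--Moore homology. Convolution is associative and depends only on homology classes. Thus $h(T)\mapsto\HBM_\bullet(T_V;k)$ is a functor on $\cH(\bS)_{\ZZ[1/M]}$, and Theorem~\ref{thm-main} applies.

If $k$ is local, choose $N$ divisible by its residue characteristic when this is positive, and arbitrary otherwise. Then $M$ is a unit in $k$.
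\end{proof}

\begin{cor}
Let $s\in S(\CC)$. The fibres $f^{-1}(s)$ and $g^{-1}(s)$ have isomorphic integral cohomology groups. Their intersection forms \eqref{eq-form} have the same ranks over every field.
\end{cor}

\begin{proof}
By proper base change, the cohomology groups become isomorphic after localising at any prime. They are finitely generated, so they are isomorphic. The ranks are multiplicities of summands in isomorphic complexes.
\end{proof}

\subsection{Homological motives}\label{subsec-hom}

Here $X$ and $Y$ are projective and $S=\Spec F$.

\begin{thm}\label{thm-hom}
The cycle $\Gamma$ is an isomorphism between the motives of $X$ and $Y$ modulo homological equivalence, with coefficients in $\ZZ[1/M]$. In particular, $K$-equivalent smooth projective varieties have isomorphic Grothendieck motives.
\end{thm}

\begin{proof}
Push the cycle $\Gamma$, its inverse and the two relations between them forward along the inclusions $T\times_\bS T'\subset T\times T'$.
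\end{proof}

\begin{cor}
Let $\ell$ be a prime and let $i\ge0$.
\begin{enumerate}
\item The Galois modules $H^i_{\mathrm{\acute et}}(X_{\overline F},\ZZ_\ell)$ and $H^i_{\mathrm{\acute et}}(Y_{\overline F},\ZZ_\ell)$ are isomorphic.
\item If $F=\CC$, the groups of integral Hodge classes of degree $2i$ modulo algebraic classes are isomorphic for $X$ and $Y$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $N=\ell$. The map $b_*a^*$ is defined over $F$, so it commutes with the Galois group. It is bijective by comparison with singular cohomology. This proves (1). The map and its inverse are algebraic, so they preserve Hodge classes and algebraic classes with coefficients in $\ZZ_{(\ell)}$. The finitely generated groups in (2) are thus isomorphic at every prime.
\end{proof}

\subsection{Complex oriented cohomology}\label{subsec-MU}

We return to an arbitrary base $S$. Let $E$ be a module spectrum over the complex cobordism spectrum $MU$; a module structure up to homotopy is enough. Then $b$ has a Gysin map in $E$-cohomology.

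\begin{thm}
Suppose that $M$ acts invertibly on $E$. Then
\[
b_*a^*:E^\bullet(X_V)\to E^\bullet(Y_V)
\]
is an isomorphism for every open set $V\subset S(\CC)$.
\end{thm}

\begin{proof}
The Pontryagin--Thom construction for $b$, followed by $a$, gives a stable map $Y_{V+}\to MU\wedge X_{V+}$. Extend it to a map of $MU$-modules
\[
\gamma:MU\wedge Y_{V+}\to MU\wedge X_{V+}.
\]
Then $b_*a^*$ is precomposition with $\gamma$. It suffices to show that the cofibre $Q$ of $\gamma$ vanishes after inverting $M$.

The map $H\ZZ\wedge_{MU}\gamma$ is a map of singular chain complexes. Its dual over a field $k$ is $b_*a^*$ on $H^\bullet(-;k)$. By Theorem~\ref{thm-sheaves}, this is an isomorphism for $k=\QQ$ and for $k=\ZZ/\ell$ with $\ell\nmid M$. Hence $H\ZZ\wedge_{MU}Q[1/M]=0$. But $Q[1/M]$ is bounded below, and its lowest non-zero homotopy group would survive in this smash product, because $MU$ is connective with $\pi_0MU=\ZZ$. So $Q[1/M]=0$.
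\end{proof}

\begin{cor}
The varieties $X$ and $Y$ have isomorphic topological $K$-groups, complex cobordism groups and Morava $K$-theory groups.
\end{cor}

\begin{proof}
Both spaces have the homotopy type of finite complexes. Each of their $K$-groups and cobordism groups is therefore finitely generated, and can be compared one prime at a time. For Morava $K$-theory at $\ell$, take $N=\ell$.
\end{proof}

\subsection{Chow motives}\label{subsec-chow}

To lift Theorem~\ref{thm-main} to rational equivalence, we need certain homologically trivial correspondences to be nilpotent. This is where the control on supports is used.

\begin{thm}\label{thm-chow}
Suppose that $\partial X\times_S\partial X$ and $\partial Y\times_S\partial Y$ have dimension at most $n+1$. Then $\Gamma$ is an isomorphism in $\cC(\bS)_\QQ$.
\end{thm}

We first recall that homological and algebraic equivalence agree rationally for divisors, even on a singular variety.

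\begin{lem}\label{lem-div}
Let $R$ be a complex variety of dimension at most $n+1$. Let $\epsilon$ be an $n$-cycle with rational coefficients whose class in $\HBM_{2n}(R;\QQ)$ is zero. Then there are a connected smooth projective curve $C$, points $c_0,c_1\in C$ and a class $\Theta\in\CH_{n+1}(C\times R)_\QQ$ with $\epsilon=\Theta_{c_1}-\Theta_{c_0}$ in $\CH_n(R)_\QQ$.
\end{lem}

\begin{proof}
Choose a closed subset $A\subset R$ of dimension at most $n$, containing the support of $\epsilon$, such that $R_0=R\setminus A$ is smooth, affine and of pure dimension $n+1$. The group $\HBM_{2n}(A;\QQ)$ is the group of $n$-cycles on $A$. By the localisation sequence, $\epsilon$ is the boundary of a class $\eta\in\HBM_{2n+1}(R_0;\QQ)$. If $R_0$ is empty, then $\epsilon=0$ and we are done.

Otherwise choose a smooth projective completion $\widehat R$ of $R_0$ which maps to a completion of $R$. Let $\rho:\widetilde R\to R$ be the part over $R$. It is proper and an isomorphism over $R_0$. The boundary of $\eta$ in $\widehat R\setminus R_0$ is a $\QQ$-divisor $\hat\epsilon$ which is homologically trivial on $\widehat R$. By naturality of the boundary map, $\rho_*(\hat\epsilon|_{\widetilde R})=\epsilon$.

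A non-zero multiple of $\hat\epsilon$ defines a point of the abelian variety $\Pic^0(\widehat R)$. Join it to the origin by the image of a smooth projective curve $C$. Pull the Poincar\'e bundle back to $C\times\widehat R$, restrict its first Chern class to $C\times\widetilde R$, and push forward to $C\times R$. A rational multiple of the result is the required $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-chow}]
Lift the inverse of $\Gamma$ in $\cH(\bS)_\QQ$ to a morphism $\Gamma'$ in $\cC(\bS)_\QQ$. It is enough to show that $\epsilon=1-\Gamma'\Gamma$ and $1-\Gamma\Gamma'$ are nilpotent. The two cases are symmetric, so we treat $\epsilon$. Extension of the ground field is injective on rational Chow groups, so we may assume that $F=\CC$.

The variety $R=X\times_\bS X$ is the union of the diagonal and $\partial X\times_S\partial X$. It has dimension at most $n+1$, and $\epsilon$ is homologically trivial on it. Take $C$ and $\Theta$ from Lemma~\ref{lem-div}, and put $z=[c_1]-[c_0]$. We may regard $\Theta$ as a morphism $h(C\times X)\to h(X)$. Then $\epsilon=\Theta\circ(z\times1)$, where $z\times1:h(X)\to h(C\times X)$ is the exterior product with $z$.

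Define $\Theta_r:h(C^r\times X)\to h(X)$ by $\Theta_1=\Theta$ and $\Theta_{r+1}=\Theta\circ(1_C\times\Theta_r)$. Exterior products commute with composition, so induction on $r$ gives
\[
\epsilon^r=\Theta_r\circ(z^{\times r}\times1).
\]
By the theorem of Voevodsky and Voisin \cite{Voe,Voi}, a zero-cycle $z$ of degree zero on a smooth projective curve satisfies $z^{\times r}=0$ in $\CH_0(C^r)_\QQ$ for large $r$. Hence $\epsilon$ is nilpotent.
\end{proof}

\begin{cor}\label{cor-chow}
Suppose that one of the following conditions holds:
\begin{enumerate}
\item $n\le5$;
\item all fibres of $f$ and $g$ have dimension at most $3$;
\item $f$ and $g$ are semi-small.
\end{enumerate}
Then $\Gamma$ is an isomorphism of rational Chow motives over $S$. In particular, $K$-equivalent smooth projective varieties of dimension at most five have isomorphic rational Chow motives.
\end{cor}

\begin{proof}
By Lemma~\ref{lem-codim}, the dimension of $\partial X\times_S\partial X$ is at most $2n-4$ in case (1), and at most $(n-2)+3$ in case (2). In case (3) it is at most $\dim X\times_SX=n$. The same bounds hold for $Y$, so Theorem~\ref{thm-chow} applies. The last assertion follows from Remark~\ref{rem-basic}(3).
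\end{proof}

\begin{remark}
For projective $X$ and $Y$ of any dimension, Theorem~\ref{thm-hom} shows that $\Gamma$ is an isomorphism of rational Chow motives as soon as homologically trivial self-correspondences of $X$ and $Y$ are nilpotent. This holds when both motives are finite-dimensional \cite{Ki}, and it is expected to hold always. We do not know how to remove this hypothesis beyond the range of Theorem~\ref{thm-chow}.
\end{remark}

\end{document}
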